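\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ran}{Ran}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Ohm's law for a particle in a wave field]
{Ohm's law and the fluctuation theorem for a driven particle
in a thermal wave field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Hamiltonian system formed by a classical band electron, a
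constant external force, and a scalar wave field at positive temperature in odd
space dimensions. The band velocity is assumed to stay below the wave speed.
For arbitrary coupling strength, temperature and force, we show that the motion
converges at an exponential rate to a steady state, which carries a nonzero
current whenever the force is nonzero. The current satisfies a large deviation
principle with the Gallavotti--Cohen symmetry. As a consequence, we obtain Ohm's
law, with a positive definite conductivity given by the Green--Kubo formula.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We study the long time behavior of a particle which is pulled by a constant
force $F\in\R^n$ and interacts with a wave field:
\begin{align}
\label{wave}
&(\pa_t^2-\Delta)\phi(t,x)=-\rho(x-q(t)),\qquad (t,x)\in(0,\infty)\times\R^n,\\
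\label{newton}
&\dot q(t)=v(p(t)),\qquad
\dot p(t)=F-\int_{\R^n}\nabla\phi(t,x)\,\rho(x-q(t))\,dx.
\end{align}
Here $q\in\R^n$ is the position, $p\in\T^n=(\R/2\pi{\mathbf Z})^n$ is the
quasi-momentum, and $v=\nabla\ve$, where $\ve$ is the band energy.
The dimension $n$ is always odd and at least $3$, and we make the following
assumptions.
\begin{itemize}
\item[(A1)] $\rho\in C_0^\infty(\R^n)$ is real, radial, and not identically zero.
\item[(A2)] $\ve\in C^\infty(\T^n)$ is real and even, its Hessian $\ve''$ is
invertible almost everywhere, and $c:=\max|v|<1$.
\end{itemize}
For example, the tight-binding band $\ve(p)=-J\sum_{i=1}^n\cos p_i$ satisfies
(A2) if $0<J<1/\sqrt n$. The system is Hamiltonian, with
$$
H=\ve(p)-F\cdot q+\frac12\int\left(|\pa_t\phi|^2+|\nabla\phi|^2\right)dx
+\int\phi(x)\rho(x-q)\,dx.
$$
It is the particle--field system of Komech--Spohn--Kunze \cite{KSK} with the
kinetic energy of an electron in a crystal.

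We start the field in its Gibbs state at inverse temperature $\beta>0$. Namely,
let $\phi_q$ be the decaying solution of $\Delta\phi_q=\rho(\cdot-q)$, and take
\begin{equation}\label{data}
q(0)=0,\quad p(0)=p_0,\quad
(\phi,\pa_t\phi)(0)=(\phi_{q(0)}+\zeta_0,\ \zeta_1),
\end{equation}
where $\zeta_0$ and $\zeta_1$ are independent centered Gaussian fields with
covariances $\beta^{-1}(-\Delta)^{-1}$ and $\beta^{-1}I$. There is no other
source of randomness.

One expects the waves to carry away the work done by the force, so that the
particle settles to a mean velocity $j(F)$. Ohm's law is the statement that
$j(F)$ is approximately $\sigma F$ for small $F$, with a finite and positive
conductivity $\sigma$. To deduce it from Hamilton's equations is an old problem
of statistical mechanics. For the periodic Lorentz gas it was proved by
Chernov--Eyink--Lebowitz--Sinai \cite{CELS} with the help of a non-Hamiltonian
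thermostat; without the thermostat the particle has no steady drift
(Chernov--Dolgopyat \cite{CD}). Boldrighini--Soloveitchik \cite{BS1, BS2}
obtained a steady drift and the Einstein relation for a rod in a planar ideal
gas, whose transversal velocities are distributed so as to limit recollisions.

For a particle coupled to fields, Bruneau--De Bi\`evre \cite{BD} derived a linear
friction law at zero temperature, with an independent field at each point of
space and a large wave speed. A related model at positive temperature was studied
numerically and by linear response theory in \cite{LPD}.
De Roeck--Fr\"ohlich--Schnelli \cite{DFS} proved the existence of a drift and the
Einstein relation for a heavy quantum particle on a lattice, weakly coupled to an
independent reservoir at each site. When a single field fills the space, diffusion
in the absence of a force was shown for a heavy and weakly coupled quantum particle
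in \cite{DF, DK}. For confined classical systems, Jak\v{s}i\'c--Pillet \cite{JP}
proved return to equilibrium, while steady states and their fluctuations were
treated in \cite{EPR, RT} for special couplings which reduce the problem to a
finite dimensional diffusion. As far as we know, neither a steady current nor
Ohm's law has been established for a particle moving through a single thermal wave
field. Our purpose is to prove both, without assuming that the coupling is weak.

In what follows, $\E$ denotes the expectation, and $\|\nu\|$ is the total variation
norm of a signed measure $\nu$. Constants may depend on $n$, $\rho$, $\ve$ and
$\beta$, which are fixed. Our first result gives the steady state.

\begin{theorem}\label{steady}
Assume {\rm (A1)} and {\rm (A2)}, and let $\beta>0$. For every $F\in\R^n$, there
exist a stationary process $(p^F(s))_{s\ge0}$ in $\T^n$ and positive constants
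$C=C(F)$, $\kappa=\kappa(F)$ such that the solution to \eqref{wave}--\eqref{data}
satisfies
\begin{equation}\label{conv}
\left\|\,{\rm Law}\bigl((p(t+s))_{s\ge0}\bigr)
-{\rm Law}\bigl((p^F(s))_{s\ge0}\bigr)\right\|\le Ce^{-\kappa t}
\end{equation}
for all $t\ge0$ and $p_0\in\T^n$. For $F=0$, the stationary process $p^0$ is
obtained by giving $p_0$ the density proportional to $e^{-\beta\ve}$,
independently of the field.
\end{theorem}

Theorem \ref{steady} will be proved in Section \ref{S4}, where we see that the
field near the particle converges as well.

We now define the steady current by $j(F)=\E\,v(p^F(0))$. Its properties are
described by our second result.

\begin{theorem}\label{ohm}
Under the assumptions of Theorem \ref{steady}, the following holds for every
$p_0\in\T^n$.

{\rm (i)} For every $F\in\R^n$, we have $q(t)/t\to j(F)$ almost surely, and
$t^{-1/2}(q(t)-j(F)t)$ converges in law to a centered Gaussian vector with a
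positive definite covariance $2D(F)$. The functions $j$ and $D$ are continuous.

{\rm (ii)} For every $F\in\R^n$ and $\theta\in\R^n$, the limit
$$
\Lambda(F,\theta)=\lim_{t\to\infty}\frac1t\log\E\,e^{\theta\cdot q(t)}
$$
exists, is independent of $p_0$, is real analytic in $\theta$, and satisfies
\begin{equation}\label{GC}
\Lambda(F,\theta)=\Lambda(F,-\beta F-\theta).
\end{equation}
The mean velocity $q(t)/t$ obeys the large deviation principle with rate function
$I_F(w)=\sup_\theta\{\theta\cdot w-\Lambda(F,\theta)\}$, and
$$
I_F(-w)=I_F(w)+\beta F\cdot w,\qquad w\in\R^n.
$$

{\rm (iii)} There is a constant $C$, independent of $F$, such that
$0<F\cdot j(F)\le C$ for all $F\ne0$.

{\rm (iv)} As $F\to0$, we have $j(F)=\sigma F+o(|F|)$, where
\begin{equation}\label{GK}
\sigma=\beta D(0)
=\beta\int_0^\infty\E\left[v(p^0(t))\otimes v(p^0(0))\right]dt
\end{equation}
is symmetric and positive definite.
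\end{theorem}

The proof of Theorem \ref{ohm} is given in Section \ref{S6}, after a study of the
generating function of $q(t)$ in Section \ref{S5}. Assertion (ii) is the
fluctuation theorem of Gallavotti--Cohen \cite{GC}, here valid for all $F$ and
$\theta$. Assertion (iv) consists of Ohm's law, the Einstein relation and the
Green--Kubo formula. By (iii), the current in the direction of the force is always
positive, but it tends to zero as $|F|\to\infty$.

We stress that the odd dimension, the compact support of $\rho$, and the condition
$c<1$ are essential to our argument. By the Huygens principle, they allow us to
split the field at any time into a part which has left the particle for good, a
compactly supported part, and a part which has not yet arrived. Iterating a
splitting of this kind is a familiar technique in obstacle scattering (see Morawetz
\cite{M} and Katayama--Kubo \cite{KK}), and the Lax--Phillips representation was
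applied to heat baths in \cite{JP}. Here it leads to an infinite dimensional Markov
process. Two difficulties remain. First, a particle in uniform subsonic motion does
not radiate, so that there is no friction term to start from. We show in Section
\ref{S3} that, around almost every thermal trajectory, no nonzero variation can
avoid radiating. This makes the transition operators compact. Second, no invariant
measure is available in advance when $F\ne0$. We obtain irreducibility by regarding
the constant force as a polynomial free wave. The passage from compactness and
irreducibility to the fluctuation theorem is as in \cite{LS, RT}, and the deduction
of linear response from \eqref{GC} goes back to Gallavotti \cite{G}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\Sigma=\R\times S^{n-1}$, with coordinates $(s,\omega)$. The scalar product of
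$L^2(\Sigma)$ and its extension to distributions are denoted by
$\jb{\cdot,\cdot}$. By the \emph{white noise on} an open set $Y\subset\Sigma$ we
mean the centered Gaussian random distribution $\eta$ on $\Sigma$ with
$\E\jb{\eta,\psi}^2=\beta^{-1}\int_Y\psi^2$. Since $n-1>n/2$, its local $H^{1-n}$
norms are square integrable. If $Y$ is smooth and bounded, it takes values in the
dual space $H^n(Y)^*$, whose elements we regard as distributions supported in
$\overline Y$.

First we rewrite the equations. Put $m=(n-1)/2$ and $a_n=(2(2\pi)^{n-1})^{-1/2}$,
and let ${\mathcal R}[\varphi](s,\omega)$ be the integral of $\varphi$ over the
hyperplane $x\cdot\omega=s$. The translation representation
$$
{\mathcal T}(\varphi_0,\varphi_1)
=a_n\left(\pa_s^m{\mathcal R}[\varphi_1]-\pa_s^{m+1}{\mathcal R}[\varphi_0]\right)
$$
extends to a unitary map from $\dot H^1(\R^n)\times L^2(\R^n)$ onto $L^2(\Sigma)$
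(see Lax--Phillips \cite[Chapter IV]{LP}). We set
$G=a_n\pa_s^{m-1}{\mathcal R}[\rho]$ and $g=G'$. By (A1), $g$ is a nonzero function
in $C_0^\infty(\R)$, independent of $\omega$, and $g(-s)=(-1)^mg(s)$. Let $[-R,R]$
be the convex hull of $\supp g$.

For a solution of finite energy, \eqref{wave} gives
$(\pa_t+\pa_s){\mathcal T}(\phi,\pa_t\phi)=-g(s-q\cdot\omega)$, while
${\mathcal T}(\phi_q,0)=-G(s-q\cdot\omega)$. By the Plancherel formula for
${\mathcal R}$ and the parity under $(s,\omega)\mapsto(-s,-\omega)$, the force
exerted by the field is
$\jb{{\mathcal T}(\phi,\pa_t\phi),\omega g(s-q\cdot\omega)}$. We define
\begin{align*}
f_t(s,\omega)&={\mathcal T}\bigl(\phi(t)-\phi_{q(t)},\pa_t\phi(t)\bigr)(t-s,\omega),\\
k(t,q)(s,\omega)&=\omega\,g(t-q\cdot\omega-s).
\end{align*}
Since $\int Gg\,ds=0$, the system becomes
\begin{equation}\label{sys}
\dot q=v(p),\qquad \dot p=F+\jb{f_t,k(t,q)},\qquad \pa_tf_t=-v(p)\cdot k(t,q).
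\end{equation}
Condition \eqref{data} says that $f_0$ is the white noise on $\Sigma$. For such data
the problem is understood in the form \eqref{sys}.

The system \eqref{sys} has a unique global solution for every
$f_0\in H^{-n}_{\rm loc}(\Sigma)$. Indeed, with $f_t=f_0+h_t$, it is an ordinary
differential equation for $(q,p,h)$ in $\R^n\times\T^n\times H^n(\Sigma)$ with a
smooth right-hand side, and $|\dot q|\le c$ bounds first $q$, then $h$, and then
$\dot p$ on finite intervals. The solution depends smoothly on $F$, $p(0)$ and
$f_0\in H^{-n}(\Sigma)$. Unless otherwise stated, we take $q(0)=0$. We write
$$
u_\omega(t)=t-q(t)\cdot\omega,\qquad
(\tau_{t,q}f)(s,\omega)=f(s+t-q\cdot\omega,\omega),\qquad
\tilde f_t=\tau_{t,q(t)}f_t.
$$
Note that $\tau_{t,q}$ preserves the law of the white noise on $\Sigma$, and that
\begin{equation}\label{speed}
1-c\le\dot u_\omega(t)<2,\qquad
\supp k(t,q(t))\subset\{|s-u_\omega(t)|\le R\}.
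\end{equation}
We fix $L$ and $T$ such that
\begin{equation}\label{LT}
(1-c)L>2R+3,\qquad (1-c)(T-L)\ge2L+3.
\end{equation}

\begin{lemma}[The Huygens principle]\label{huygens}
Let $t\ge0$.

{\rm (a)} If we add to $f_0$ a distribution supported in $\{s\ge u_\omega(t)+R\}$,
then $(q,p,h)$ is unchanged on $[0,t]$.

{\rm (b)} If we add to $f_0$ a distribution supported in $\{s\le-R\}$, then
$(q,p,h)$ is unchanged on $[0,\infty)$.

{\rm (c)} $(q(t+\cdot)-q(t),\,p(t+\cdot),\,\tau_{t,q(t)}f_{t+\cdot})$ is the
solution to \eqref{sys} with the data $(0,p(t),\tilde f_t)$.
\end{lemma}

Assertions (a) and (b) follow from \eqref{speed} and uniqueness, because a
distribution annihilates any test function which vanishes to infinite order on its
support. Assertion (c) follows from $\tau_{t,q}k(t+t',q+q')=k(t',q')$.

Next we introduce the state space
$$
\X=\T^n\times W,\qquad
W=\left\{f\in H^{-n}(\{s>-R\});\ f=0\ \text{for}\ s>R\right\}.
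$$
It is separable, complete and connected. We fix a bounded linear extension operator
$f\mapsto\bar f$ from $W$ to $H^{-n}(\Sigma)$. The \emph{solution starting from}
$x=(p,f)\in\X$ is the solution with $p(0)=p$ and $f_0=\bar f+\eta$, where $\eta$ is
the white noise on $\{s>R\}$. The corresponding expectation is $\E_x$.

Choose smooth functions $0\le\chi_i(s)\le1$ equal to $1$ for $s\le R+4^{-i}$ and to
$0$ for $s\ge R+2\cdot4^{-i}$. Since $\E\|\chi_i\eta\|_{H^{-n}}^2\le C4^{-i}$, we
have $\chi_i\eta\to0$ almost surely. For a distribution $f$, let $\Gamma f\in W$ be
the limit of $\chi_if$ in $H^{-n}(\{s>-R\})$ if it exists, and $0$ otherwise. It
depends only on the restriction of $f$ to $\{-R<s<R+1\}$. We define
$$
X_t=(p(t),\Gamma\tilde f_t)\in\X.
$$
The following decomposition is the basis of our argument.

\begin{lemma}\label{decomposition}
For the solution starting from $x\in\X$ and any $t\ge0$, we have
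$$
\tilde f_t=f^\flat+\eta^\sharp,\qquad f^\flat=\lim_{i\to\infty}\chi_i\tilde f_t,
$$
where $f^\flat$ is supported in $\{s\le R\}$, and $\eta^\sharp$ is a white noise on
$\{s>R\}$ independent of the pair formed by $f^\flat$ and $(q,p)|_{[0,t]}$.
\end{lemma}

\begin{proof}
Let $\delta>0$, and let ${\mathcal F}^\delta$ be generated by $(q,p)|_{[0,t]}$ and
the restriction of $\tilde f_t$ to $\{s<R+\delta\}$. Divide $\R^n$ into cubes of
diameter less than $\delta$. Let $Q$ be one of them, pick $y\in Q$, and put
$\Sigma_Q=\{s<t-y\cdot\omega+R+3\delta\}$. By Lemma \ref{huygens} (a), the event
$\{q(t)\in Q\}$, as well as its intersection with any event of
${\mathcal F}^\delta$, is determined by the restriction of $\eta$ to $\Sigma_Q$. On
this event, the restriction of $\tilde f_t$ to $\{s>R+4\delta\}$ equals that of
$\tau_{t,q(t)}\eta$, and involves only the noise outside $\Sigma_Q$. Summing over
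$Q$, we see that this restriction is a white noise independent of
${\mathcal F}^\delta$.

Letting $\delta\to0$, we find that the restriction of $\tilde f_t$ to $\{s>R\}$ is a
white noise independent of $\bigcap_\delta{\mathcal F}^\delta$. Hence
$\eta^\sharp=\lim(1-\chi_i)\tilde f_t$ exists almost surely and has the required
law. The remainder $f^\flat$ is measurable with respect to
$\bigcap_\delta{\mathcal F}^\delta$.
\end{proof}

By Lemmas \ref{huygens} and \ref{decomposition}, given the history of $(q,X)$ up to
time $t$, the process $(q(t+\cdot)-q(t),X_{t+\cdot})$ has the law of the one
starting from $X_t$. In particular $X$ is a Markov process. We denote the law of
$(q(t),X_t)$ by $Q_F^t(x,\cdot)$ and that of $X_t$ by $P_F^t(x,\cdot)$. The problem
\eqref{wave}--\eqref{data} corresponds to the random initial state
$(p_0,\Gamma f_0)$, where $f_0$ is the white noise on $\Sigma$.

\begin{lemma}\label{tight}
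There is a constant $C$ such that $\E_x\|\Gamma\tilde f_t\|_{H^{1-n}}\le C$ for all
$t\ge L$, $x\in\X$ and $F\in\R^n$. Consequently, for each $\delta>0$ there is a
compact set ${\mathcal K}_\delta\subset\X$ such that
$P^t_F(x,{\mathcal K}_\delta)\ge1-\delta$ for all these $t$, $x$ and $F$.
\end{lemma}

\begin{proof}
By the Markov property we may take $t=L$. Since $u_\omega(L)>2R$, on $\{s>-R\}$ we
have $\Gamma\tilde f_L=\chi_0(\tau_{L,q(L)}(\eta+h_L)-\eta^\sharp)$. Here $|q(L)|$
and $\|h_L\|_{L^2}$ are bounded by deterministic constants independent of $x$ and
$F$. Thus the norm in question is bounded by a constant times
$1+\|\eta\|+\|\eta^\sharp\|$, with $H^{1-n}$ norms on a fixed bounded set. The
second assertion follows from the Rellich theorem.
\end{proof}

The Hamiltonian structure enters through the next lemma, which is the transient
fluctuation identity (cf.\ \cite{BK, ES}) for our system.

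\begin{lemma}\label{reversal}
Let $p(0)$ have the density proportional to $e^{-\beta\ve}$, and let $f_0$ be an
independent white noise on $\Sigma$. Then, for $t\ge0$ and bounded Borel $\Phi$,
\begin{equation}\label{transient}
\E\,\Phi(q(t),p(0),p(t))
=\E\left[e^{-\beta F\cdot q(t)}\Phi(-q(t),-p(t),-p(0))\right].
\end{equation}
Moreover, the law $\pi$ of $X_0$ has full support in $\X$ and is invariant under
$P_0^t$.
\end{lemma}

\begin{proof}
Let $\mu$ be the law of $(p(0),f_0)$, and allow $q(0)$ to be arbitrary. We claim
that the evolution from time $0$ to time $t$ preserves the measure
$M=e^{\beta F\cdot q}dq\otimes\mu$.

Take an orthonormal basis $e_i\in C_0^\infty(\Sigma)$ of $L^2(\Sigma)$, and replace
$k$ in \eqref{sys} by its projection $k_l$ on the span of $e_1,\dots,e_l$. The new
system moves only $q$, $p$ and $\jb{f,e_i}$ with $i\le l$. In these variables it is
divergence free and conserves $\ve(p)-F\cdot q+\frac12\sum_{i\le l}\jb{f,e_i}^2$.
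Hence it preserves $M$. All derivatives of $k_l-k$ in $(t,q)$ tend to zero in
$L^2(\Sigma)$, locally uniformly. By the Sobolev imbedding in $(t,q)$, along a
subsequence we have $\jb{f_0,k_l}\to\jb{f_0,k}$ in $C^1_{\rm loc}$ almost surely.
Then the solutions $(q,p,h)$ converge in $\R^n\times\T^n\times L^2$. Testing with
bounded continuous cylinder functions compactly supported in $q$, and using
$|q(t)-q(0)|\le t$ and dominated convergence, we obtain the claim.

Put $(Sf)(s,\omega)=(-1)^{m+1}f(t-s,-\omega)$. Then $Sk(t-t',q)=k(t',q)$. Since $v$
is odd, $t'\mapsto(q(t-t'),-p(t-t'),Sf_{t-t'})$ is again a solution, and the map
which sends the initial data to those of this solution preserves $M$. Therefore,
with $\Delta q=q(t)-q(0)$ and $\vartheta\in C_0(\R^n)$,
$$
\int\vartheta(q(0))\Phi(\Delta q,p(0),p(t))\,dM
=\int\vartheta(q(t))\Phi(-\Delta q,-p(t),-p(0))\,dM.
$$
By translation invariance, the law of $(\Delta q,p(0),p(t),\tilde f_t)$ under $\mu$
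is independent of $q(0)$. Integrating in $q(0)$, we get \eqref{transient}.

If $F=0$, the map $(q,p,f)\mapsto(q,p,\tau_{t,q}f)$ also preserves $M$. Integrating
$\vartheta(q(t))\Phi(p(t),\tilde f_t)$ in the same way, we see that
$(p(t),\tilde f_t)$ has the law $\mu$, so that $\pi$ is invariant. Finally, $\pi$
has full support because the Cameron--Martin space $L^2(\{|s|<R\})$ of its Gaussian
factor is dense in $W$.
\end{proof}

We shall use the Titchmarsh convolution theorem (see \cite[Theorem 4.3.3]{H}) in the
following form.

\begin{lemma}\label{titchmarsh}
Let $\Psi\in L^1(\R)$ be nonzero, and let $[a,b]$ be the convex hull of its support.
Then the convex hull of the support of $s\mapsto\int g(u-s)\Psi(u)\,du$ is
$[a-R,b+R]$.
\end{lemma}

We close this section with a lemma on images of Gaussian measures. Let $Y_0$ and
$Y_1$ be disjoint, smooth and bounded open subsets of $\Sigma$, where $Y_1$ may be
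empty but $Y_0$ is not. Put $B_i=H^n(Y_i)^*$ and $B=B_0\times B_1$, so that
$B^*\subset L^2(Y_0\cup Y_1)\subset B$ with Hilbert--Schmidt imbeddings. Let
$\gamma=\gamma_0\otimes\gamma_1$ be the law on $B$ of the white noise on
$Y_0\cup Y_1$. We recall Kuo's change of variables theorem \cite{Kuo}: if
$\Theta=I+K$ is a $C^1$ diffeomorphism of an open set $U\subset B$ onto an open set,
and $K:U\to B^*$ is of class $C^1$, then $\gamma(\Theta(A))=\int_AJ_\Theta\,d\gamma$
for Borel sets $A\subset U$, where
\begin{equation}\label{jacobian}
J_\Theta(w)=|\det(I+K'(w))|\,
\exp\Bigl(-\beta\jb{w,K(w)}-\frac\beta2\|K(w)\|_{L^2}^2\Bigr).
\end{equation}

\begin{lemma}\label{image}
Let $y$ range over a metric space, and for $w=(w_0,w_1)\in B$ let
$$
\Xi_y(w)=(z_y(w),\,w_1+K_y(w))\in\R^l\times B_1,
$$
where $z_y:B\to\R^l$ and $K_y:B\to B_1^*$ are continuous in $(y,w)$ together with
their derivatives in $w$. Suppose that $\Xi_{y_0}'(w)$ is surjective for
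$\gamma$-almost every $w$ in an open set $O$. Then the image $\nu_y$ of $1_O\gamma$
under $\Xi_y$ satisfies $\nu_{y_0}\ll dz\otimes\gamma_1$, and
$\|\nu_y-\nu_{y_0}\|\to0$ as $y\to y_0$.
\end{lemma}

\begin{proof}
The points of $O$ where $\Xi'_{y_0}$ is surjective form an open set. By a countable
partition of unity, it suffices to prove the assertions for $\vartheta\gamma$ in
place of $1_O\gamma$, where $0\le\vartheta\le1$ is continuous and supported in a
small neighborhood of such a point $w_*$.

Take orthonormal $e_1,\dots,e_l\in C_0^\infty(Y_0)$, and put
\begin{align*}
\Pi w&=(\jb{w_0,e_1},\dots,\jb{w_0,e_l},w_1),\\
\Theta_y^0(w)&=w+\sum_{i=1}^l\bigl(z_{y,i}(w)-\jb{w_0,e_i}\bigr)e_i+K_y(w),
\end{align*}
so that $\Pi\Theta^0_y=\Xi_y$. The operator $A=(\Theta^0_{y_0})'(w_*)$ is a compact
perturbation of the identity, and $\Ran A+\ker\Pi=B$. Since $B^*\cap\ker\Pi$ is
dense in $\ker\Pi$, it contains a complement of $\Ran A$. Let $A_1$ be the
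orthogonal projection on $\ker A$ followed by an isomorphism onto this complement.
Then $\Theta_y=\Theta_y^0+A_1$ still satisfies $\Pi\Theta_y=\Xi_y$, and
$\Theta_{y_0}'(w_*)$ is invertible.

By the inverse function theorem with a parameter, $\Theta_y$ is a diffeomorphism on
a fixed neighborhood $U$ of $w_*$ for $y$ near $y_0$. Each point of
$\Theta_{y_0}(U)$ lies in $\Theta_y(U)$ for $y$ close enough to $y_0$, and its
preimage converges as $y\to y_0$. If $\supp\vartheta\subset U$, the image of
$\vartheta\gamma$ under $\Theta_y$ has the density
$(\vartheta/J_{\Theta_y})\circ\Theta_y^{-1}$ on $\Theta_y(U)$. By \eqref{jacobian}
these densities converge pointwise on $\Theta_{y_0}(U)$. As their integrals are all
equal, they converge in $L^1(\gamma)$. It remains to apply $\Pi$, which maps
$\gamma$ to a measure equivalent to $dz\otimes\gamma_1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
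\section{Continuity of the Transition Probabilities}\label{S3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The goal of this section is the following smoothing property.

\begin{proposition}\label{feller}
Let $t\ge T$. Then $Q_F^t(x,\cdot)$ is absolutely continuous with respect to
$dq\otimes\pi$, and it depends continuously on $(F,x)\in\R^n\times\X$ in the total
variation norm.
\end{proposition}

To apply Lemma \ref{image}, we study the adjoint of the linearization of \eqref{sys}
along a solution. Let $k'=\pa_qk=-(\omega\otimes\omega)g'(t-q\cdot\omega-s)$. The
adjoint system for $(\alpha,\xi,\psi)\in\R^n\times\R^n\times L^2(\Sigma)$ reads
\begin{equation}\label{adj}
\dot\alpha=\jb{\psi_t,k'}v-\jb{f_t,k'}\xi,\qquad
\dot\xi=\ve''(p)\bigl(\jb{\psi_t,k}-\alpha\bigr),\qquad
\pa_t\psi_t=-\xi\cdot k.
\end{equation}
A direct computation shows that
$\alpha\cdot\delta q+\xi\cdot\delta p+\jb{\psi,\delta f}$ is constant in time for
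each solution $(\delta q,\delta p,\delta f)$ of the linearized system with
$\delta f\in L^2$. The substitution $u=u_\omega(t)$ gives
\begin{equation}\label{rad}
\psi_0(s,\omega)-\psi_t(s,\omega)=\int_0^{u_\omega(t)}g(u-s)\Psi(u,\omega)\,du,
\end{equation}
where $\Psi$ is defined by
\begin{equation}\label{Psi}
\Psi(u_\omega(t),\omega)=\frac{\omega\cdot\xi(t)}{1-v(p(t))\cdot\omega}.
\end{equation}

\begin{lemma}\label{marginal}
For any $F$, any starting point $x$, and $0<t_1<\dots<t_l$, the laws of
$(q(t_i),p(t_i))_{i\le l}$ and of $(q(t_i),v(p(t_i)))_{i\le l}$ are absolutely
continuous.
\end{lemma}

\begin{proof}
We lift $p$ to $\R^n$. The variables $(q(t_i),p(t_i))$ are smooth functions of the
noise on $Y_0=\{R<s<R+2t_l\}$. Suppose that a covector $(\alpha_i,\xi_i)_{i\le l}$
annihilates the range of their derivative. Solve \eqref{adj} backward, starting from
zero after time $t_l$ and adding $(\alpha_i,\xi_i,0)$ on crossing $t_i$. The
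assumption means that $\psi_0=0$ on $Y_0$, and hence for all $s>R$, by
\eqref{speed}. Since $\Psi$ is supported in $\{u\ge0\}$, \eqref{rad} and Lemma
\ref{titchmarsh} give $\Psi=0$. Thus $\xi$ vanishes identically, and so do all
$\xi_i$ and $\psi$. By \eqref{adj}, $\alpha$ is constant between the jumps and
\begin{equation}\label{hess}
\ve''(p(t))\alpha(t)=0.
\end{equation}

Applying this with $l=1$ and $\alpha_1=0$, we see that the derivative of $p(t)$ is
always surjective for $t>0$. By Lemma \ref{image} with $Y_1=\emptyset$, $p(t)$ has a
density. Hence, by (A2), almost surely $\ve''(p(t))$ is invertible at all rational
$t>0$. Then \eqref{hess} forces all $\alpha_i$ to vanish, and Lemma \ref{image}
gives the first assertion. The second follows because $v$ is a local diffeomorphism
on an open set of full measure.
\end{proof}

Let $\A_t$ be the space of solutions to \eqref{adj} on $[0,t]$ such that
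\begin{equation}\label{nonrad}
\psi_0=0\quad\text{for }s>R,\qquad
\psi_t=0\quad\text{for }s<u_\omega(t)-R-3.
\end{equation}
These are the variations with neither incoming nor outgoing radiation. By
\eqref{speed}, restriction maps $\A_t$ injectively into $\A_{t'}$ for $t'<t$.

\begin{lemma}\label{key}
For any $F$ and any starting point $x$, we have $\A_T=\{0\}$ almost surely.
\end{lemma}

\begin{proof}
For an element of $\A_L$, \eqref{LT} and \eqref{nonrad} give
$$
\psi_L=-1_{\{s>R\}}\int_0^L\xi(t)\cdot k(t,q(t))\,dt.
$$
The right-hand side is a compact operator applied to $(\alpha,\xi,\psi)(L)$. Thus the
unit ball of $\A_L$ is compact, and $\dim\A_L<\infty$. The same compactness shows
that the condition $\A_T\ne\{0\}$ is closed with respect to the noise, and so it
defines an event.

We apply Lemma \ref{decomposition} at time $L$, and fix $f^\flat$ and the trajectory
on $[0,L]$. This fixes the coefficients of \eqref{adj} on $[0,L]$, and hence $\A_L$.
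It suffices to show that $\A_T=\{0\}$ for almost every $\eta^\sharp$.

Put $U_\omega=u_\omega(L)+2L$. Let ${\mathcal V}$ be the space of smooth functions
$\Psi$ on $\{0\le u\le U_\omega\}$ for which there is an element of $\A_L$ with
$$
\psi_0(s,\omega)=\int_0^{U_\omega}g(u-s)\Psi(u,\omega)\,du
\qquad\text{for }s<U_\omega-R.
$$
By Lemma \ref{titchmarsh}, $\psi_0$ determines $\Psi$. Therefore ${\mathcal V}$ is
finite dimensional, and it does not depend on $\eta^\sharp$. On the other hand,
\eqref{LT} gives $u_\omega(T)\ge U_\omega+3$. By \eqref{rad} and \eqref{nonrad}, for
any $\eta^\sharp$ and any element of $\A_T$, the function \eqref{Psi} restricts to
an element of ${\mathcal V}$.

For $\Psi\in{\mathcal V}$, $L<t<2L$ and $|q-q(L)|<t-L$, let $\Psi_e$ and $\Psi_o$ be
the even and odd parts of the function $\omega\mapsto\Psi(t-q\cdot\omega,\omega)$.
On the open set of $(\Psi,q)$ where $\Psi_o\not\equiv0$, we define the smooth map
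$$
V_t(\Psi,q)=\left(\int_{S^{n-1}}(\omega\otimes\omega)\Psi_o^2\,d\omega\right)^{-1}
\int_{S^{n-1}}\omega\,\Psi_o\Psi_e\,d\omega.
$$
If $\Psi$ comes from an element of $\A_T$ and $q=q(t)$, then \eqref{Psi} yields, with
$v=v(p(t))$,
$$
\Psi_o=\frac{\omega\cdot\xi(t)}{1-(v\cdot\omega)^2},\qquad
\Psi_e=(v\cdot\omega)\Psi_o.
$$
Hence $v(p(t))=V_t(\Psi,q(t))$ whenever $\xi(t)\ne0$.

Fix $l$ with $nl>\dim{\mathcal V}$. If $\xi$ does not vanish identically on $[L,2L]$,
it is nonzero at some rational times $t_1<\dots<t_l$ in $(L,2L)$. Then
$(q(t_i),v(p(t_i)))_{i\le l}$ belongs to the range of
$$
(\Psi,q_1,\dots,q_l)\longmapsto\bigl(q_i,V_{t_i}(\Psi,q_i)\bigr)_{i\le l}\in\R^{2nl}.
$$
This smooth map is independent of $\eta^\sharp$, and its domain has dimension less
than $2nl$, so that its range is a null set. We apply Lemma \ref{marginal} to the
solution starting from $X_L$, and take the union over the rational times. It follows
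that, for almost every $\eta^\sharp$, all elements of $\A_T$ satisfy $\xi=0$ on
$[L,2L]$.

For such an element $\psi_t$ is constant on $[L,2L]$. But $\psi_L$ vanishes for
$s>u_\omega(L)+R$, and $\psi_{2L}$ vanishes for $s<u_\omega(2L)-R-3$. By \eqref{LT}
these two regions cover $\Sigma$. Hence $\psi=0$ on $[L,2L]$, and \eqref{hess} holds
there. By Lemma \ref{marginal}, $\ve''(p(3L/2))$ is almost surely invertible. Then
$(\alpha,\xi,\psi)$ vanishes at time $3L/2$, and therefore identically.
\end{proof}

\begin{proof}[Proof of Proposition \ref{feller}]
Write $y=(F,x)$ and fix $y_0$. Near $y_0$ we lift $p$ to $\R^n$. For
$|\bar q|\le ct$ we put
$$
Y_0=\{R<s<t-\bar q\cdot\omega-R-2\},\qquad
Y_1=\{|s-t+\bar q\cdot\omega|<R+2\}.
$$
For $w\in B$ we solve \eqref{sys} with $w_0+w_1$ in place of $\eta$, and define
$$
\Xi_y(w)=\bigl(q(t),\,p(t),\,w_1+h_t|_{Y_1}\bigr).
$$
By Lemma \ref{huygens} (a), discarding the noise beyond $Y_1$ changes neither the
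event $\{|q(t)-\bar q|<1\}$ nor, on this event, the trajectory and the space $\A_t$.
On this event $(q(t),X_t)$ is the image of $\Xi_y(w)$ under the Borel map
$$
Z(q,p,w_1)=(q,\,p\bmod2\pi,\,\Gamma\tau_{t,q}w_1),\qquad |q-\bar q|<1,
$$
which does not depend on $y$. The preimage under $Z$ of a null set of $dq\otimes\pi$
is a null set of $dq\,dp\otimes\gamma_1$.

Let $O$ be the set of $w$ such that $|q(t)-\bar q|<1$ when $y=y_0$. For $w\in O$, the
range of $\Xi_{y_0}'(w)$ is closed and of finite codimension, since $\Xi_{y_0}'(w)$
is a compact perturbation of $w\mapsto(0,0,w_1)$. Suppose that it is annihilated by
$(\alpha,\xi,\psi)\in\R^{2n}\times H^n(Y_1)$. Extend $\psi$ by zero, and solve
\eqref{adj} with these values at time $t$. Then $\psi_0=0$ on $Y_0\cup Y_1$. Beyond
$Y_1$ we have $\psi_0=\psi_t=0$ by \eqref{speed}. Hence the solution belongs to
$\A_t$. By Lemma \ref{key}, $\Xi_{y_0}'(w)$ is surjective for almost every $w\in O$,
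and Lemma \ref{image} applies.

Finally, take a finite continuous partition of unity $\{\vartheta_i\}$ on
$\{|q|\le ct\}$, subordinate to unit balls with centers $\bar q_i$ in this set. Let
$\nu_{y,i}$ and $Z_i$ be the measure of Lemma \ref{image} and the map $Z$ for
$\bar q=\bar q_i$, and let $N_y$ be the sum of the images of
$\vartheta_i(q)\nu_{y,i}$ under $Z_i$. Then $N_y\le Q^t_F(x,\cdot)$, with equality at
$y=y_0$. We have $N_{y_0}\ll dq\otimes\pi$ and $\|N_y-N_{y_0}\|\to0$. Since all
$Q_F^t(x,\cdot)$ have mass one, the proposition follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{steady}}\label{S4}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For $\theta\in\C^n$ and a bounded Borel function $\Phi$ on $\X$, we set
$$
({\mathcal L}^t_{F,\theta}\Phi)(x)=\E_x\left[e^{\theta\cdot q(t)}\Phi(X_t)\right].
$$
These operators form a semigroup in $t$, and ${\mathcal L}^t_{F,0}=P^t_F$. Let $C_b$
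be the space of bounded continuous functions on $\X$. Since $|q(t)|\le t$,
Proposition \ref{feller} shows that for $t\ge T$ they map bounded families of Borel
functions to bounded equicontinuous families, and that they are entire in $\theta$ as
operators on $C_b$.

For $t\ge2T$ they are compact on $C_b$. Indeed, if $\{\Phi_i\}$ is bounded, a
subsequence of ${\mathcal L}^T_{F,\theta}\Phi_i$ converges uniformly on compact sets
by the Ascoli theorem. By Lemma \ref{tight}, its image under
${\mathcal L}^{t-T}_{F,\theta}$ converges uniformly on $\X$.

Fix $t\ge2T$. We call a nonempty closed set $A\subset\X$ \emph{$F$-absorbing} if
$P_F^t(x,A)=1$ for all $x\in A$.

\begin{lemma}\label{irreducible}
For every $F$ and every $t\ge2T$, the only $F$-absorbing set is $\X$.
\end{lemma}

\begin{proof}
First let $F=0$, and let $A$ be $0$-absorbing. Since $P^t_01_A\ge1_A$ and $\pi$ is
invariant, we have $P_0^t1_A=1_A$ almost everywhere with respect to $\pi$. As $\pi$
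has full support, the continuous function $P_0^t1_A$ takes only the values $0$ and
$1$. By connectedness it equals $1$. Hence $\pi(A)=1$, and $A=\X$.

Let $d$ be the least nonnegative integer with $\int s^dg(s)\,ds\ne0$. Let
${\mathcal P}_i$ be the space of polynomials in $s$ of degree less than $i$ with
coefficients in $C^\infty(S^{n-1})$, where ${\mathcal P}_0=\{0\}$. For
$b\in{\mathcal P}_{d+1}$ the vector $F_b=\jb{b,k(t',q)}$ is independent of $(t',q)$.
It vanishes for $b\in{\mathcal P}_d$, and it takes every value as $b$ runs through
the functions $s^d\,\omega\cdot a$ with $a\in\R^n$. If $(q,p,f)$ solves \eqref{sys}
with the force $F+F_b$, then $(q,p,f+b)$ solves it with the force $F$.

For $x=(p,f)\in\X$ we write $x+b=(p,f+1_{\{|s|<R\}}b)$. Since $X_t$ depends only on
the noise in a fixed bounded set, the Cameron--Martin theorem shows that
$P^t_F(x+b,\cdot)$ is equivalent to the law of $X_t+\tau_{t,q(t)}b$ for the solution
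starting from $x$ with the force $F+F_b$. Moreover,
$\tau_{t,q}b-b\in{\mathcal P}_i$ if $b\in{\mathcal P}_{i+1}$. Thus we obtain the
following for $0\le i\le d$:
\begin{equation}\label{shift}
\parbox{0.8\textwidth}{if $A$ is $F$-absorbing and $A+{\mathcal P}_i=A$, then $A-b$
is $(F+F_b)$-absorbing for every $b\in{\mathcal P}_{i+1}$.}
\end{equation}

Every $F$-absorbing set meets the compact set ${\mathcal K}_{1/2}$. The intersection
of a chain of such sets is therefore nonempty. It is $F$-absorbing, because it
reduces to a countable intersection by the Lindel\"of property. By the Zorn lemma it
suffices to show that a minimal $F$-absorbing set $A$ equals $\X$.

Suppose that $A+{\mathcal P}_i=A$ for some $i<d$; this is trivial for $i=0$. Let
$b\in{\mathcal P}_{i+1}$ and $x\in A$. By \eqref{shift}, $A-\delta b$ is
$F$-absorbing for every real $\delta$. For small $|\delta|$, Proposition \ref{feller}
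shows that $P_F^t(x,\cdot)$ and $P_F^t(x-\delta b,\cdot)$ are not mutually singular.
Hence $A\cap(A-\delta b)$ is nonempty, and so it is $F$-absorbing. By minimality
$A+\delta b\subset A$, and iteration gives $A+{\mathcal P}_{i+1}=A$.

We conclude that $A+{\mathcal P}_d=A$. Choose $b\in{\mathcal P}_{d+1}$ with $F_b=-F$.
By \eqref{shift}, $A-b$ is $0$-absorbing. Therefore $A=\X$.
\end{proof}

We deduce that a real function $\Phi\in C_b$ with $\Phi\le P_F^t\Phi$ for some
$t\ge2T$ is constant. In fact, we have
$\sup\Phi\le\frac12\sup\Phi+\frac12\max_{{\mathcal K}_{1/2}}\Phi$, so that the
supremum is attained, and the set where it is attained is $F$-absorbing.

Put $P=P_F^{2T}$, and suppose that $P\Phi=\lambda\Phi$ with $|\lambda|=1$ and
$\Phi\ne0$. Then $|\Phi|\le P|\Phi|$, so that $|\Phi|$ is constant. It follows that
$\Phi(X_{2T})=\lambda\Phi(x)$ almost surely, and $P\Phi^i=\lambda^i\Phi^i$ for all
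$i\ge1$. A compact operator has only finitely many eigenvalues of modulus one. Hence
$\lambda^i=1$ for some $i\ge1$, and $P^i\Phi=\Phi$. Therefore $\Phi$ is constant and
$\lambda=1$. This eigenvalue is algebraically simple, because the powers of $P$ are
bounded.

Consequently $P^l$ converges in norm, at an exponential rate, to a projection onto
the constants. In other words, there is a unique $P$-invariant probability measure
$\pi_F$, and $P^l(x,\cdot)$ converges to it exponentially in total variation,
uniformly in $x$. For any $t\ge0$ the measure $\pi_FP_F^t$ is also $P$-invariant, and
so it equals $\pi_F$. We obtain
\begin{equation}\label{mix}
\sup_{x\in\X}\|P_F^t(x,\cdot)-\pi_F\|\le Ce^{-\kappa t},\qquad t\ge0.
\end{equation}
Let $p^F$ be the momentum of the solution whose initial state has the law $\pi_F$.
Then \eqref{conv} follows from \eqref{mix} and the Markov property. By Lemma
\ref{reversal} we have $\pi_0=\pi$. Theorem \ref{steady} is proved. \qed

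%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Generating Function of the Displacement}\label{S5}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we describe $\E_xe^{\theta\cdot q(t)}$ for large $t$, first for all
real $\theta$, and then for small complex $\theta$, locally uniformly in $F$.

\begin{proposition}\label{global}
For $F,\theta\in\R^n$ there exist $\Lambda(F,\theta)\in\R$ and $C=C(F,\theta)$ such
that
\begin{equation}\label{twosided}
C^{-1}\le e^{-t\Lambda(F,\theta)}\,\E_xe^{\theta\cdot q(t)}\le C,
\qquad t\ge0,\ x\in\X.
\end{equation}
The function $\Lambda(F,\cdot)$ is convex and real analytic.
\end{proposition}

\begin{proof}
The continuous function $P^{2T}_F(\cdot,\supp\pi_F)$ equals $1$ almost everywhere
with respect to $\pi_F$, and hence on $\supp\pi_F$. By Lemma \ref{irreducible},
$\supp\pi_F=\X$.

Put ${\mathcal L}={\mathcal L}^{2T}_{F,\theta}$. If $\Phi\in C_b$ is nonnegative and
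nonzero, then ${\mathcal L}^l\Phi\ge e^{-2lT|\theta|}P_F^{2lT}\Phi$. By \eqref{mix},
this has a positive infimum for large $l$. Thus each nonzero element of the positive
cone of $C_b$ is mapped into the interior of the cone by some power of the compact
operator ${\mathcal L}$. The Krein--Rutman theorem \cite[Section 6]{KR} states that
the spectral radius of such an operator is a positive, algebraically simple
eigenvalue with an eigenvector in the interior of the cone, and that all other
eigenvalues have smaller modulus. We denote this eigenvalue by
$e^{2T\Lambda(F,\theta)}$.

Comparing the function $1$ with multiples of the eigenvector, we get \eqref{twosided}
when $t$ is a multiple of $2T$, and then for all $t$, since $|\dot q|\le1$. Convexity
follows from the H\"older inequality, and analyticity from the perturbation theory of
an isolated simple eigenvalue.
\end{proof}

\begin{proposition}\label{local}
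Let $F_0\in\R^n$. There exist $\delta>0$ and $t_1>0$ with the following properties.
The function $\Lambda$ extends continuously to
$\{F\in\R^n,\ \theta\in\C^n;\ |F-F_0|<\delta,\ |\theta|<\delta\}$, and the extension
is holomorphic in $\theta$. For any initial law and all large integers $l$, we have
there
\begin{equation}\label{expansion}
\E\,e^{\theta\cdot q(lt_1)}=\exp\bigl(lt_1\Lambda(F,\theta)+r_l(F,\theta)\bigr),
\end{equation}
where $r_l$ is holomorphic in $\theta$, uniformly bounded, and $r_l(F,0)=0$.
\end{proposition}

\begin{proof}
By \eqref{mix} we can choose $t_0\ge T$ with
$\|P_{F_0}^{t_0}(x,\cdot)-\pi_{F_0}\|\le1/100$ for all $x$. By Proposition
\ref{feller}, we have $\|P_F^{t_0}(x,\cdot)-\pi_{F_0}\|\le2/100$ for
$x\in{\mathcal K}_{1/100}$ and $F$ near $F_0$. Put $t_1=T+t_0$. Lemma \ref{tight}
gives $\|P_F^{t_1}(x,\cdot)-\pi_{F_0}\|\le4/100$ for all $x$.

Hence, for small $\delta$, the operator ${\mathcal L}={\mathcal L}^{t_1}_{F,\theta}$
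lies within $1/20$ of the projection $\Phi\mapsto\int\Phi\,d\pi_{F_0}$. The resolvent
of this projection has norm at most $12$ outside the open discs of radius $1/3$ about
$0$ and $1$. By the Neumann series, the spectrum of ${\mathcal L}$ lies in these
discs, and the second disc contains exactly one simple eigenvalue
$\lambda(F,\theta)$. This eigenvalue and its spectral projection $\Pi_{F,\theta}$ are
holomorphic in $\theta$ and uniformly bounded, and
$$
{\mathcal L}^l1=\lambda^l\left(\Pi_{F,\theta}1+O(2^{-l})\right)
$$
uniformly. Since $\Pi_{F,0}1=1$, the Cauchy estimates give
$|\Pi_{F,\theta}1-1|\le1/4$ after decreasing $\delta$. This proves \eqref{expansion}
with $\Lambda=t_1^{-1}\log\lambda$, which agrees with the previous definition for real
$\theta$. Finally, for fixed $x$, $\lambda$ is the uniform limit of the ratios
$({\mathcal L}^{l+1}1)(x)/({\mathcal L}^l1)(x)$, and these are continuous in
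$(F,\theta)$ by Proposition \ref{feller}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{ohm}}\label{S6}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We define $2D(F)=\nabla_\theta^2\Lambda(F,0)$. Take the initial law $\pi_F$ in
\eqref{expansion} and differentiate the logarithm at $\theta=0$. The derivatives of
$r_l$ are bounded by the Cauchy estimates, and so
\begin{equation}\label{jD}
j(F)=\nabla_\theta\Lambda(F,0),\qquad
2D(F)=\lim_{l\to\infty}\frac{\Cov q(lt_1)}{lt_1}.
\end{equation}
By Proposition \ref{local} and the Cauchy formula, the derivatives of $\Lambda$ in
$\theta$ are jointly continuous near $\theta=0$. In particular $j$ and $D$ are
continuous.

Given the states $X_0,X_{t_1},\dots,X_{lt_1}$, the increments of $q$ between these
times are independent. Hence, in the steady state,
$$
\Cov q(lt_1)\ge l\,\E\left[\Cov\bigl(q(t_1)\mid X_0,X_{t_1}\bigr)\right].
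$$
By Proposition \ref{feller}, the conditional law of $q(t_1)$ on the right-hand side
has a density. Therefore $D(F)$ is positive definite.

Putting $\theta=\sqrt{-1}\,a/\sqrt{lt_1}$ with $a\in\R^n$ in \eqref{expansion}, we
obtain the central limit theorem along the times $lt_1$. Taking small real $\theta$
and using the Chebyshev inequality, we see that $|q(lt_1)/(lt_1)-j(F)|$ exceeds any
fixed positive number only with a probability exponentially small in $l$. The
Borel--Cantelli lemma gives the almost sure convergence. Both statements extend to
all times because $|\dot q|\le1$. This proves (i).

The existence and analyticity of the limit in (ii) follow from Proposition
\ref{global}. For the initial law $\pi$, \eqref{transient} gives
$\E e^{\theta\cdot q(t)}=\E e^{-(\beta F+\theta)\cdot q(t)}$, and \eqref{twosided}
turns this into \eqref{GC}. Since $\Lambda(F,\cdot)$ is finite and differentiable on
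$\R^n$, the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} yields the large
deviation principle with its Legendre transform as the rate function. The symmetry of
$I_F$ follows from \eqref{GC} by the substitution $\theta\mapsto-\beta F-\theta$.

Next let $F\ne0$. The convex function $\ell(a)=\Lambda(F,-a\beta F)$ vanishes at
$a=0$ and $a=1$, and $\ell''(0)>0$ by (i). Hence $-\beta F\cdot j(F)=\ell'(0)<0$. On
the other hand, \eqref{sys} and Lemma \ref{decomposition} give
$$
\frac d{dt}\ve(p(t))
=F\cdot v(p(t))+v(p(t))\cdot\bigl\langle\Gamma\tilde f_t,k(0,0)\bigr\rangle.
$$
In the steady state the left-hand side has mean zero, and by Lemma \ref{tight} the
mean of the last term is bounded independently of $F$. This proves (iii).

Finally, \eqref{GC} says that $\Lambda(F,\cdot)$ is even about the point $-\beta F/2$,
so that its gradient vanishes there. By \eqref{jD} and the continuity of
$\nabla^2_\theta\Lambda$ at $(0,0)$, we get
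$$
j(F)=\left(\int_0^1\nabla_\theta^2\Lambda\Bigl(F,-\frac{a\beta F}2\Bigr)da\right)
\frac{\beta F}2=\beta D(0)F+o(|F|).
$$
Put $C_v(t)=\E[v(p^0(t))\otimes v(p^0(0))]$. Since $v$ is odd, $v(p^0(0))$ has mean
zero, and \eqref{mix} shows that $C_v$ decays exponentially. By \eqref{transient} with
$F=0$, $C_v(t)$ is symmetric. Thus in equilibrium
$\Cov q(t)=2\int_0^t(t-t')C_v(t')\,dt'$, and \eqref{jD} gives
$D(0)=\int_0^\infty C_v(t)\,dt$. This is \eqref{GK}, and Theorem \ref{ohm} is proved.
\qed

\end{document}
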